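# Geodesic trees and Robinson–Schensted–Knuth shapes with general weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Robinson–Schensted–Knuth shape of a large matrix with independent entries whose law is not exactly solvable, for instance Gaussian entries. We prove that the optimal families of order $N$ disjoint paths which define the shape have a deterministic limit density and obey a local law. The same local law determines the fluctuations: the shapes of finitely many submatrices, in arbitrary relative position, converge jointly to a Gaussian process whose covariance is an integral over their overlaps.

No exact formulas are used. The main step shows that, in the non-degenerate local limits of the dual linear program, the tree of geodesics contains at most one doubly infinite path.

## 1. Introduction

The Robinson–Schensted correspondence attaches a partition $\lambda$ of $n$ to every permutation of $n$ letters. By Greene's theorem [G], $\lambda_1+\dots+\lambda_k$ is the largest size of a union of $k$ increasing subsequences. A uniform permutation produces the Plancherel measure. The resulting diagram has a limit shape [LS], [VK] and Gaussian fluctuations around it [IO]. After poissonization its correlation functions are determinants of the discrete Bessel kernel [BOO], [J2], which Borodin [B] derived from a discrete Riemann–Hilbert problem.

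Knuth's extension (RSK) applies to matrices, and $\lambda_1+\dots+\lambda_k$ becomes the largest weight of $k$ disjoint lattice paths. For independent geometric or exponential entries the shape is again determinantal [J1]. This approach has two limitations. It is not available for general laws of the entries. Even in solvable cases, it describes several submatrices jointly only in special relative positions, cf. [BO].

In this paper we treat the bulk of the shape, where $k$ is proportional to the size of the matrix, for a general class of laws and arbitrary submatrices. We obtain a limit shape for the optimal paths, a local law, and a limiting Gaussian process.

Earlier universality results concern a single path in a thin rectangle [BS], [BM]. The estimates of [BGHH] for many paths assume curvature and tail bounds that come from solvability. For recent progress on the limit shape of one path with general weights, see [JRS]. Gaussian limits for ground state energies are known for the random field Ising model [C2] and the monomer–dimer model [KR]. Our problem is a dimer model without monomers, so it has an unbounded height function, and its macroscopic slope must be shown to be unique. We know of no published fluctuation theorem in this regime for non-solvable weights.

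Several ideas are borrowed. The counting in §4 is that of Burton and Keane [BK]. It was applied to geodesics by Licea and Newman [LN], and to domain walls by Newman and Stein [NS] and Sheffield [S]. §5 adapts the argument of Aizenman and Wehr [AW], in a multiscale form close to [DHP]. §6 is a substitute for the variational principle of [CKP]. The passage from overlaps to a Gaussian limit follows Chatterjee [C1].

§2 states the results. §3 passes to matchings and introduces the geodesic tree, whose local limits are studied in §4. §5 shows that almost optimal matchings are weakly close to the optimal one. §6 constructs almost optimal matchings that depend locally on the weights. §7 completes the proof.

## 2. Statement of the problem

Let $\xi=(\xi_v)_{v\in\mathbb Z^2}$ be independent standard Gaussian variables, and set
$$w_v=u(\xi_v).$$
Here $u$ is a $C^2$ bijection of $\mathbb R$ with $u'>0$, and $u',u''$ grow at most polynomially. Thus $w_v$ has a continuous, strictly positive density on $\mathbb R$. Gaussian and logistic weights are examples.

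Write $\tau_v\xi=\xi_{v+\cdot}$. For $0\le\rho<1$ put $\xi^\rho=\rho\xi+\sqrt{1-\rho^2}\,\tilde\xi$, where $\tilde\xi$ is an independent copy of $\xi$.

A *$k$-family* in $\{1,\dots,m\}\times\{1,\dots,n\}$ consists of $k$ disjoint up-right paths, the $i$-th going from $(1,i)$ to $(m,n-k+i)$. Let $G_k$ be the largest total weight of the sites of a $k$-family, and put $\lambda_k=G_k-G_{k-1}$. This is the piecewise linear extension of the RSK shape to real matrices [NY]. Other rectangles are treated by translation.

Let $\mathbf r=(R,\kappa)$, where $R\subset\mathbb R^2$ is a rectangle with sides parallel to the axes and $\kappa>0$ is smaller than both sides. Put
$$G_N(\mathbf r)=G_{\lfloor\kappa N\rfloor}(NR\cap\mathbb Z^2),$$
and let $X_v$ be the indicator that the optimal family covers $v$.

**Theorem 2.1.** *For every $\mathbf r$ there is a measurable function $\Xi_{\mathbf r}(x,\xi)\in[0,1]$, $x\in R$, with the following properties.*

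*(a) For every continuous $\phi$ on $\mathbb R^2$ and every square integrable function $\psi$ of $\xi$,*
$$\frac1{N^2}\sum_v\phi(v/N)\,\psi(\tau_v\xi)\,X_v\longrightarrow\int_R\phi(x)\,\mathbb E\big[\psi(\xi)\,\Xi_{\mathbf r}(x,\xi)\big]\,dx\quad\text{in }L^1.\tag{2.1}$$
*The same limit holds for any random family of expected weight $\mathbb EG_N(\mathbf r)-o(N^2)$. In particular, all such families have the limit density $\mathbb E\,\Xi_{\mathbf r}(x,\xi)$, and*
$$N^{-2}G_N(\mathbf r)\to g(\mathbf r)=\int_R\mathbb E[w_0\,\Xi_{\mathbf r}(x,\xi)]\,dx.$$

*(b) The process $\mathbf r\mapsto N^{-1}(G_N(\mathbf r)-\mathbb EG_N(\mathbf r))$ converges in finite-dimensional distributions to a centered Gaussian process with covariance*
$$\mathcal C(\mathbf r,\mathbf r')=\int_{R\cap R'}\int_0^1\mathbb E\big[u'(\xi_0)\,u'(\xi_0^\rho)\,\Xi_{\mathbf r}(x,\xi)\,\Xi_{\mathbf r'}(x,\xi^\rho)\big]\,d\rho\,dx.\tag{2.2}$$
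*The covariances converge as well, and $\mathcal C(\mathbf r,\mathbf r)>0$.*

**Corollary 2.2.** *Fix $R$, with shorter side $\kappa_0$, and let $\lambda$ be the shape of $NR\cap\mathbb Z^2$. For $f\in C^1_c(0,\kappa_0)$, the variable $N^{-1}\sum_kf(k/N)(\lambda_k-\mathbb E\lambda_k)$ converges to a centered Gaussian variable of variance*
$$\iint f'(\kappa)f'(\kappa')\,\mathcal C\big((R,\kappa),(R,\kappa')\big)\,d\kappa\,d\kappa'.$$

**Remark 2.3.** We do not compute $\Xi_{\mathbf r}$, nor do we prove that it takes only the values $0$ and $1$. Nothing is claimed about individual rows or the edge of the shape. The proof of Lemma 4.6 uses positivity of the density on the whole line, so nonnegative weights are not covered. Only the existence of $g$ extends at once to all integrable weights, by approximation, since $G_k$ is 1-Lipschitz in the $\ell^1$ norm.

## 3. Matchings and geodesic trees. Finite volume

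Until §7 we fix $\mathbf r$. Constants $c,C>0$ may depend on $\mathbf r$ and $u$.

Replace each site $v$ by a white node $v^+$ and a black node $v^-$. Join $v^+$ to $v^-$ by a *site edge* of cost $w_v$. Join $v^+$ to $(v+e_1)^-$ and $(v+e_2)^-$ by *free edges* of cost $0$. This is the honeycomb lattice. We write $\mathsf c$ for the vector of costs, and $Z_v$ for the value of a vector $Z$ on the site edge of $v$.

Deleting the edges of one of the three directions leaves disjoint doubly infinite paths, the *zigzags*. They are rows, columns or antidiagonals, and the antidiagonals consist of the free edges. The deleted edges between two neighbouring zigzags form a *ladder*.

Every $k$-family covers the corners $x+y\le k+1$ and $x+y\ge m+n-k+1$. Let $H$ be the part of the honeycomb over the rectangle between these two antidiagonal segments, with $v^-$ removed on the first and $v^+$ removed on the second. A family gives a perfect matching of $H$: take its steps, and the site edges of the uncovered sites. This is a bijection. Hence
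$$G_N=\sum_{v\in NR}w_v-F_N,\qquad F_N=\min_M\langle\mathsf c,M\rangle.$$

Free edges contain no cycle, so every nonzero circulation has as its cost a nonzero linear form in $w$. Therefore the minimizer $M$ is almost surely unique. We have $X_v=1-M_v$ on $NR$, where $M_v=0$ in the corners.

**Heights.** We use the standard dictionary between matchings and stepped surfaces. Matchings of the whole honeycomb are boundaries of order ideals in $\mathbb Z^3$. Matchings of $H$ are plane partitions in a box with sides $k,m-k,n-k$. We extend them outside $H$ as the empty partition.

For a function $h$ on faces, let $dh_e$ be its left value minus its right value at the edge $e$, oriented from white to black. The vector $\frac13+dh$ sums to $1$ at every node. Call $h$ *admissible* if $dh\ge-\frac13$. Admissibility is preserved by convex combinations, maxima and minima. Each matching $Y$ equals $\frac13+dh_Y$ for an admissible $h_Y$.

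Let $h^-\le h^+$ be the heights of the empty and the full box. They agree on the boundary of $H$ and outside it. Inside, $h^+-h^-\ge c\operatorname{dist}(\cdot,\partial H)$. We normalize them so that $N^{-1}h^\pm(N\cdot)$ converge, which they do at rate $O(1/N)$.

An admissible $h$ with $h^-\le h\le h^+$ gives a *fractional matching* of $H$, that is, a nonnegative vector with unit node sums. By Birkhoff's theorem this is a mixture of perfect matchings. Put $\bar h=(h^-+h^+)/2$.

**Lemma 3.1.** *Let $0<\gamma<1$, and let $h$ be admissible on $H$ with $h^--\gamma N\le h\le h^++\gamma N$. Some fractional matching of $H$ equals $\frac13+(1-\sqrt\gamma)\,dh+\sqrt\gamma\,d\bar h$ at distance more than $C\sqrt\gamma N$ from $\partial H$.*

*Proof.* Truncate $(1-\sqrt\gamma)h+\sqrt\gamma\,\bar h$ from below by $h^-$ and from above by $h^+$. The truncation has no effect where $h^+-h^-\ge2\sqrt\gamma N$. ∎

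**The tree.** Direct each unmatched edge from white to black, with length $\mathsf c_e$. Direct each matched edge from black to white, with length $-\mathsf c_e$. This is the *residual graph*. Its directed cycles are the alternating cycles, so they have positive length. It is strongly connected, because $H$ is connected and each of its edges belongs to some perfect matching.

Fix a white root and let $\pi$ be the distance to it. Geodesics to the root are almost surely unique and form a spanning tree $T$. Every node other than the root has exactly one outgoing arc in $T$, its *arrow*. A black node has only one outgoing arc, so $M\subset T$.

The *slack* of the edge $e$ with white end $W$ and black end $B$ is
$$s_e=\mathsf c_e+\pi(B)-\pi(W).$$
It vanishes on $T$ and is positive elsewhere. For every real vector $Z$ with unit node sums,
$$\langle s,Z\rangle=\langle\mathsf c,Z\rangle-F_N.\tag{3.1}$$

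**Lemma 3.2.** *The expected sum of $s_e$ over the edges at distance at least $\varepsilon N$ from $\partial H$ is at most $C_\varepsilon N^2$.*

*Proof.* Apply Lemma 3.1 to $(1-t)\bar h$ with $t=t(\varepsilon)$ small. This gives a fractional matching that is at least $t/6$ on these edges. Substitute it in (3.1). The right-hand side is at most $2\sum|w_v|$. ∎

**Lemma 3.3.** *Fix $r$. Consider the event that $e\notin T$, $s_e<\delta$, and either $e$ is a site edge or the geodesics from both ends of $e$ traverse a site edge within $r$ steps. Its probability tends to $0$ with $\delta$, uniformly in $N$ and $e$.*

*Proof.* If $e$ is a site edge, put $a=e$. Otherwise consider the first site edges on the two geodesics. They are distinct, since otherwise $e$ would lie on a cycle of free edges. They cannot both lie on both geodesics, since each would then precede the other in $T$. Let $a$ be one that lies on only one geodesic.

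In both cases $s_e=\pm w_a\pm(\pi(p)-\pi(q))$, where $p,q$ are nearby nodes whose geodesics avoid $a$. There are boundedly many choices of $a,p,q$.

Fix such a choice and all weights except $w_a$. As $w_a$ varies, $M$ takes at most two values. For each of them, $\pi(p)$ and $\pi(q)$ equal distances in the residual graph with $a$ deleted, and these do not involve $w_a$. So $w_a$ must lie in boundedly many fixed intervals of length $2\delta$. ∎

## 4. Matchings and geodesic trees. Infinite volume

Consider random fractional matchings $Y$, defined along some sequence $N\to\infty$ on any probability space carrying $\xi$. Call them *almost optimal* if $\mathbb E\langle s,Y\rangle=o(N^2)$.

A *box* is a square of sites, together with their nodes, edges and adjacent faces. Call a box *regular* if $\sum s_eY_e<1$ over its edges and at least one of the following holds in it:

- neither $M$ nor $Y$ contains a site edge;
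- the oscillation of $h_Y-h_M$ is at most $1$.

**Proposition 4.1.** *Let $Y$ be almost optimal perfect matchings, and fix $\ell$ and $\varepsilon$. Choose a site $x$ uniformly among those at distance at least $\varepsilon N$ from $\partial H$. The box of side $\ell$ centered at $x$ is regular with probability tending to $1$.*

The proof needs five lemmas on local limits. By Lemma 3.2, the collection $(w,M,T,s,Y)$ seen from $x$ is tight. Take any subsequential limit. It is stationary, and $w$ is i.i.d. Every node has one arrow, $T$ has no cycles, and $M\subset T$. Moreover $s=0$ on $T$, $s_eY_e=0$ for all $e$, and $\mathsf c-s$ is the gradient of a potential $\pi$ defined up to a constant.

We repeatedly use *recurrence*: a stationary subset of $\mathbb Z$ is almost surely empty or unbounded in both directions. For example, if half of a zigzag lies in $T$, then all of it does. The next five statements hold almost surely in the limit.

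**Lemma 4.2.** *For each direction, either $M$ has no edge of that direction, or each half of each ladder of that direction contains infinitely many edges of $M$. The same holds for $Y$.*

*Proof.* If half of a ladder contains finitely many, then the ladder contains none, by recurrence. Matched edges on neighbouring ladders interlace, because they cut the zigzag between them into pieces with an even number of nodes. So a neighbouring ladder contains at most one matched edge, hence none. Continue inductively. ∎

**Lemma 4.3.** *No row or column is contained in $T$.*

*Proof.* Otherwise, by recurrence, two fixed rows $y\ne y'$ (or two columns) lie in $T$ with positive probability. On this event
$$\sum_{i=0}^{j-1}(w_{(i,y)}-w_{(i,y')})=D_j-D_0,\qquad D_j=\pi((j,y)^-)-\pi((j,y')^-).$$
The sequence $D_j$ is stationary, hence tight. The left-hand side is a nondegenerate random walk, whose probability of lying in a fixed interval tends to $0$. This is a contradiction. ∎

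Call the configuration *layered* if some antidiagonal is contained in $T$.

**Lemma 4.4.** *In a layered configuration, neither $M$ nor $Y$ has a site edge. In a non-layered one, $s_e>0$ for all $e\notin T$.*

*Proof.* In a non-layered configuration every geodesic leaves its antidiagonal after finitely many steps, so Lemma 3.3 gives the second claim. That lemma also gives $s_e>0$ for site edges outside $T$ in every configuration.

Now let an antidiagonal lie in $T$. At most one of its nodes has its arrow off the antidiagonal, since between two such nodes some node would have two arrows. By recurrence there is none. So the antidiagonal is a directed path, and its nodes are matched along it.

The site edges at its white nodes are thus unmatched and are not arrows. They have positive slack, so $Y$ avoids them too. They form a ladder, and Lemma 4.2 applies. ∎

**Lemma 4.5.** *In a non-layered configuration, every node can be reached in the residual graph from every doubly infinite directed path $A\subset T$.*

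*Proof.* By Lemma 4.3 and recurrence, the past of $A$ is not eventually contained in a zigzag. We distinguish cases by the number of directions used by $M$.

*Three directions.* Let $I\subset\mathbb Z^3$ be the order ideal of $M$. By Lemma 4.2 it meets every line parallel to an axis. Hence adding to $I$ any cube, with all cubes below it, is a finite change. If the cube is outside $I$, its three upper faces belong to the new surface. So every edge belongs to a matching that differs from $M$ in finitely many edges. Every edge therefore lies on a directed cycle, and the residual graph is strongly connected.

*Two directions.* The zigzags made of these two directions are directed paths. By recurrence, both orientations occur infinitely often on either side. All remaining edges point from one zigzag to the next, in the same sense. The past of $A$ visits zigzags arbitrarily far upstream. From there one can travel any distance in either orientation and reach any prescribed node.

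*One direction.* Contracting $M$ gives the lattice $\mathbb Z^2$ directed up and right, whose straight lines are zigzags. Both coordinates tend to $-\infty$ along the past of $A$, so every node can be reached. ∎

**Lemma 4.6.** *In a non-layered configuration, $T$ does not contain two disjoint doubly infinite directed paths.*

*Proof.* Suppose that it does with positive probability. By Lemmas 4.4, 4.5 and recurrence, we can choose boxes $\Lambda\subset\Lambda'$, numbers $K,K',\delta,p>0$ and an integer $q\ge2K/\delta$ such that, for every $L$, the following event has probability at least $p$.

1. $T$ contains disjoint finite directed paths $A,B$ whose first $L+1$ nodes lie outside $\Lambda$. Inside $\Lambda$ there are residual paths from $A$ to $B$ and from $B$ to $A$.
2. The edges touching $\Lambda$ have total slack less than $K$.
3. Each antidiagonal meeting $\Lambda$ has $q$ *spare* edges with $s_e>\delta$ that lie in $\Lambda'$ and do not touch $\Lambda$.
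4. $|w_v|<K'$ on $\Lambda'$.

This event is open. So for large $N$ in the subsequence it occurs around $x$ with probability at least $p/2$. From now on we work in finite volume.

*Counting.* Call a node *heavy* if a directed path of the tree with $L$ arcs ends there. Call it a *fork* if it has two heavy children. The heavy nodes form a subtree. Its leaves have disjoint sets of descendants, each of size at least $L$. So there are at most $CN^2/L$ forks, and
$$\mathbb P(x+\Lambda\text{ contains a fork})\le C|\Lambda|/L.\tag{4.1}$$

*A new tree.* Continue $A$ and $B$ to the root. At least one continuation avoids the other path, since the two endpoints cannot be ancestors of each other. Say the continued path $\Gamma\supset B$ avoids $A$.

Take a simple residual path from $A$ to $B$ inside $x+\Lambda$. Stop it at its first node $y$ on $\Gamma$, and start it at its last earlier node on $A$. Redirect the arrows along it. This leaves $\Gamma$ unchanged and creates no cycle. We obtain a spanning tree $T'\supset M$ in which $y$ is a fork, fed by $A$ and by $\Gamma$.

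*New weights.* Let $e_1,\dots,e_j$ be the new arrows and $f_1,\dots,f_j$ those they replace. Put $s'_{e_i}=0$, $s'_{f_i}=s_{e_i}$, and $s'=s$ elsewhere. On each antidiagonal, form the sum of $s'-s$ over horizontal edges minus its sum over vertical edges. This has absolute value less than $2K$. Cancel it by changing $s'$ on the $q$ spare edges by equal absolute amounts. These amounts are less than $\delta$, so $s'$ vanishes on $T'$ and is positive elsewhere.

Summing along antidiagonals now gives a function $\theta$ on nodes, supported in $x+\Lambda'$, with $s'_e-s_e=\theta(B_e)-\theta(W_e)$ on every free edge. Here $B_e,W_e$ are the black and white ends of $e$. The costs
$$\mathsf c'_e=\mathsf c_e+s'_e-s_e-\theta(B_e)+\theta(W_e)$$
vanish on free edges, so they come from site weights $w'$. These differ from $w$ only in $x+\Lambda'$, and by bounded amounts. The potential $\pi+\theta$ shows that for $w'$ the optimal matching is $M$, the geodesic tree is $T'$, and the slack is $s'$.

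*Change of variables.* The local choices made (old arrows, new arrows, spare edges) take boundedly many values. Fix one. Then $w\mapsto w'$ is injective, because $w'$ determines $M$ and $T'$, hence $T$, $s$ and $w$.

For fixed $M$ and $T$ the map is linear. It is the identity on the subspace where $\mathsf c$ is a gradient. On the quotient, the alternating sums of $\mathsf c$ around the faces are free coordinates, since they are the differences of neighbouring weights along antidiagonals. For any spanning tree, the slacks of the non-tree edges are related to these coordinates by a unimodular matrix. In slack coordinates our map is a permutation followed by a shear. Thus it preserves Lebesgue measure.

The density of a weight is continuous and positive. By condition 4, the joint density at $w'$ is at least a constant times that at $w$. Hence $x+\Lambda$ contains a fork with probability at least $c'p$, where $c'>0$ does not depend on $L$ or $N$. For large $L$ this contradicts (4.1). ∎

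*Proof of Proposition 4.1.* Regularity is an open condition, so it suffices to check it in every limit. The layered case is Lemma 4.4.

In the non-layered case $s_eY_e=0$ gives $Y\subset T$. The components of $M\triangle Y$ are then disjoint directed paths or cycles in $T$. Cycles are impossible, and by Lemma 4.6 there is at most one path. So $h_Y-h_M$ takes at most two values, which differ by $1$. ∎

## 5. Almost optimal matchings

The one remaining path might have positive density. We now show that it cannot be detected by a noisy copy of the weights.

**Proposition 5.1.** *Fix $\rho<1$. Let $Y$ be almost optimal, and let $b_v\in[-1,1]$ be functions of $\xi^\rho$, possibly depending on $N$. Then*
$$\mathbb E\,\Big|\sum_vb_v\,u'(\xi_v)\,(Y_v-M_v)\Big|=o(N^2).$$

Write $\xi=\rho\xi^\rho+\sqrt{1-\rho^2}\,\zeta$, with $\zeta$ independent of $\xi^\rho$. We condition on $\xi^\rho$, so that $b$ is fixed.

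Fix $\delta>0$ and $K>1$. Call a box $B\subset H$ of side $\ell$ *tame* if
$$\sum_{e\in B}s_e+\sum_{v\in B}u'(\xi_v)^2\le K\ell^2,\qquad\max_B|\xi_v|\le\log\ell.$$
Call it *exceptional* if it is tame and some perfect matching $Y'$ of $H$ satisfies
$$\sum_{e\in B}s_eY'_e<1,\qquad\operatorname{osc}_B(h_{Y'}-h_M)\le1,\qquad\Big|\sum_{v\in B}b_vu'(\xi_v)(Y'_v-M_v)\Big|\ge\delta\ell^2.$$
We apply these terms only to values of $\xi$ for which $M$ and $T$ are unique.

**Lemma 5.2.** *There are $c_0>0$ and $\ell_0$, depending only on $\delta,K,\rho,u$, with the following property. Let $B'\subset B$ be boxes of sides $\ell'\ge0$ and $\ell\ge\max(\ell_0,\ell'^4)$. Let $\mathcal A$ be the event that $B$ can be made exceptional by changing $\xi$ inside $B'$. Then*
$$\mathbb P(\mathcal A\mid\xi^\rho,\ \zeta|_{B^c})\le1-c_0.$$

*Proof.* The event $\mathcal A$ is a projection of a Borel set, so it is measurable after completion.

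Suppose first that $B$ is exceptional. Let $\Delta=h_{Y'}-h_M$, shifted so that $|\Delta|\le1$ on $B$. Let $\chi$ be a $[0,1]$-valued function on faces that vanishes outside $B$ and next to its boundary, equals $1$ at distance $\eta\ell$ from the boundary, and has increments at most $2/(\eta\ell)$. Put
$$Z=M+d(\chi\Delta).$$
This vector has unit node sums and equals $M$ outside $B$. On each edge it is a convex combination of $M$ and $Y'$, up to an error $2/(\eta\ell)$.

Call $M$ and $Z$ the *test vectors*. With $Q=1+2K/\eta$, each test vector $V$ satisfies
$$\langle s,V\rangle\le Q\ell,\qquad\langle\hat s,V\rangle\ge-Q\ell,\tag{5.1}$$
where $\hat s$ is the slack of any configuration in which $B$ is tame.

Let $\beta=b\,\mathbf 1_{B\setminus B'}$ and $\Phi(V)=\sum\beta_vu'(\xi_v)V_v$. Let $P^-\le P^+$ be the values of $\Phi$ on the two test vectors. Choose $\eta=\eta(\delta,K)$ small and $\ell$ large. By the Cauchy–Schwarz inequality and tameness,
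$$P^+-P^-\ge\tfrac12\delta\ell^2,\qquad|P^\pm|\le2\sqrt K\,\ell^2,\qquad\frac{\delta\ell}{6\sqrt K}\le\|\beta\|_2\le\ell.\tag{5.2}$$
If the lower bound on $\|\beta\|_2$ fails, then $\mathcal A$ is empty, so we may assume it.

Condition also on the component of $\zeta$ orthogonal to $\beta$. Then $\xi=\xi^0+t\beta$, where $t$ is a centered Gaussian variable with standard deviation comparable to $1/\ell$. Fix $D$, to be chosen below. Let $S$ be the set of $t\in[-D/\ell,D/\ell]$ for which $\mathcal A$ holds. For each $t\in S$ choose an exceptional modification, with costs $\mathsf c^t$ and associated $\Phi_t$, $P_t^\pm$.

Let $t<t'$ lie in $S$, and let $V,V'$ be test vectors for $t,t'$ respectively. By (3.1) and (5.1),
$$\langle\mathsf c^{t'}-\mathsf c^t,\,V'-V\rangle\le4Q\ell.$$
The two cost vectors differ only in $B$. The sites of $B'$ contribute $O(\ell'^2\log^C\ell)$. On $B\setminus B'$ we use Taylor's formula, with total remainder $O(D^2\log^C\ell)$. Both errors are at most $\ell$ once $\ell\ge\ell_0(D)$. Hence
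$$(t'-t)\big(\Phi_{t'}(V')-\Phi_t(V)\big)\le(4Q+2)\ell.$$

Put $Q'=4(4Q+2)/\delta$. If $t'-t\ge Q'/\ell$, we obtain
$$P^+_{t'}\le P^-_t+\tfrac14\delta\ell^2\le P^+_t-\tfrac14\delta\ell^2.$$
By (5.2), a $Q'/\ell$-separated subset of $S$ has at most $1+16\sqrt K/\delta$ points. Thus $S$ has measure at most $Q''/\ell$, where $Q''$ depends only on $\delta$ and $K$.

Take $D=Q''$. The complement of $S$ in $[-D/\ell,D/\ell]$ has measure at least $D/\ell$. On it the density of $t$ is at least a constant times $\ell$. ∎

*Proof of Proposition 5.1.* Sampling from a Birkhoff decomposition and using Jensen's inequality, we may assume that $Y$ is a perfect matching.

Take $\ell_1\ge\ell_0$ and $\ell_{j+1}=\ell_j^4$ for $j<J$, and consider the nested grids of these mesh sizes. Discard the boxes of side $\ell_J$ that come within $\varepsilon N$ of $\partial H$. Each remaining site lies in boxes $B_1\subset\dots\subset B_J$.

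Let $\mathcal A_j$ be the event of Lemma 5.2 for $B_{j-1}\subset B_j$, with $B_0=\varnothing$. The events $\mathcal A_{j+1},\dots,\mathcal A_J$ do not depend on $\zeta|_{B_j}$. Successive conditioning shows that all $J$ boxes are exceptional with probability at most $(1-c_0)^J$.

Next consider the boxes that violate the first tameness condition. The maximal ones are disjoint, so by Lemma 3.2 their expected total area is at most $C_\varepsilon N^2/K$, whatever $J$ is. The second condition fails for some $B_j$ with probability at most
$$\sum_j\ell_j^2\,\mathbb P(|\xi_0|>\log\ell_j).$$
This is small for large $\ell_1$, uniformly in $J$. Finally, Proposition 4.1 with side $3\ell_J$ shows that $B_J$ is regular for all but an expected $o(N^2)$ sites. Sub-boxes of a regular box are regular.

Take the maximal grid boxes that are tame, regular and not exceptional. They are disjoint. On each of them, $|\sum b_vu'(\xi_v)(Y_v-M_v)|$ is at most $\delta$ times the area.

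The expected proportion of uncovered sites can be made arbitrarily small, by choosing $\varepsilon$, then $K$, then $\ell_1$ and $J$, and letting $N\to\infty$. By Cauchy–Schwarz their contribution to the sum is then also small. Since $\delta$ was arbitrary, the claim follows. ∎

## 6. Local approximations

We build almost optimal matchings of a large hexagon by superposing solutions for translates of a smaller one.

**Proposition 6.1.** *Let $\gamma>0$. There is a function $\Psi(x,\xi)\in[0,2]$, continuous in $x$ and depending on finitely many coordinates of $\xi$, and there are fractional matchings $Y$ of $H$, such that for all large $N$*
$$\mathbb E\langle s,Y\rangle\le\gamma N^2,\qquad\mathbb E\sum_{v\in H}|Y_v-\Psi(v/N,\tau_v\xi)|\le\gamma N^2.$$

*Proof.* Write $H_N$ for the hexagon at scale $N$, and put $f_*=\liminf N^{-2}\mathbb EF_N$. Fix small $\varepsilon$ and $\eta\ll\varepsilon$. Take a large $n$ from a sequence realizing $f_*$, and then $N\gg n$. Below, $o(1)$ refers to $N\to\infty$ followed by $n\to\infty$.

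Heights are uniformly Lipschitz. So the matchings of $H_n$ can be split into at most $C_\eta$ classes, within each of which heights differ by at most $\eta n$. By the Gaussian Poincaré inequality, the minimal cost in a class has variance $O(n^2)$. Hence in some deterministic class the expected minimal cost is at most $\mathbb EF_n+C_\eta n$. Fix the height $h^\circ$ of one member of that class.

For $z\in\mathbb Z^2$, translate the class by $z$ and let $M^z$ be its minimizer for the weights $w$, extended to the plane. Its height satisfies $|h^z(p)-h^\circ(p-z)|\le\eta n$. Here faces and edges are located by their sites.

Let $\varphi$ be a standard smooth mollifier of radius $\varepsilon$, and put
$$a_z(p)=n^{-2}\varphi\Big(\frac pN-\frac{p-z}n\Big),\qquad\tilde Y_e=\sum_za_z(e)M^z_e.$$
We have $\sum_za_z(p)=1+o(1)$, and $\sum_z|a_z(p)-a_z(p')|\le C/(\varepsilon n)$ for neighbours $p,p'$. Also $\tilde Y_v=\Psi(v/N,\tau_v\xi)$ for a function $\Psi$ of the required kind.

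Define
$$\mathfrak h(x)=n^{-3}\sum_y\varphi(x-y/n)\,h^\circ(y),$$
$$h(p)=N\mathfrak h(p/N)+\sum_za_z(p)\big(h^z(p)-h^\circ(p-z)\big).$$
By summation by parts, the increment of $N\mathfrak h(\cdot/N)$ across $e$ is $\sum_za_z(e)\,dh^\circ_{e-z}+o(1)$. In the second term of $h$, the variation of the coefficients $a_z$ contributes $O(\eta/\varepsilon)$. Therefore, uniformly on $H_N$,
$$\tfrac13+dh=\tilde Y+O(\eta/\varepsilon)+o(1).$$

Since $\tilde Y\ge0$, the function $(1-t)h$ is admissible for some $t=O(\eta/\varepsilon)+o(1)$. It lies between $h^-$ and $h^+$ up to an error $O(\varepsilon+t)N$, because the rescaled extremal heights converge. Lemma 3.1 gives a fractional matching $Y$ with
$$\|Y-\tilde Y\|_1\le C\sqrt{\varepsilon+t}\,N^2.$$

Put $\mu(y)=\mathbb E[w_yM^0_y]$, which is bounded. Summing first over $v$ for fixed $y=v-z$,
$$\frac1{N^2}\,\mathbb E\langle\mathsf c,\tilde Y\rangle=\frac1{N^2}\sum_{v\in H_N}\sum_za_z(v)\,\mu(v-z)=\frac1{n^2}\sum_{y\in H_n}\mu(y)+O(\varepsilon)+o(1).$$
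The right-hand side is at most $f_*+O(\varepsilon)+o(1)$. By Cauchy–Schwarz, replacing $\tilde Y$ with $Y$ changes this by $O((\varepsilon+t)^{1/4})$. Since $\mathbb EF_N\ge(f_*-o(1))N^2$, formula (3.1) completes the proof. ∎

## 7. The limit shape and the Gaussian process

Let $\mathcal H\subset R$ be the limit of $H_N/N$. With $\Psi$ from Proposition 6.1, put
$$\Xi^\gamma(x,\xi)=\mathbf 1_R(x)-\mathbf 1_{\mathcal H}(x)\Psi(x,\xi).$$
Propositions 5.1 and 6.1, with a diagonal argument, give for each fixed $\rho<1$
$$\lim_{\gamma\to0}\ \limsup_{N\to\infty}\ \sup_b\ \frac1{N^2}\,\mathbb E\Big|\sum_vb_vu'(\xi_v)\big(X_v-\Xi^\gamma(v/N,\tau_v\xi)\big)\Big|=0.\tag{7.1}$$
The supremum is over functions $b$ of $\xi^\rho$ with $|b_v|\le1$. By truncation, (7.1) also holds for $|b_v|\le u'(\xi^\rho_v)$. By Proposition 5.1 it remains true when $X$ is replaced by an almost optimal family.

*Proof of Theorem 2.1(a).* First let $\psi=u'(\xi_0)\psi_0$, where $\psi_0$ is bounded and depends on finitely many coordinates. Apply (7.1) to a multiple of $b_v=\phi(v/N)\psi_0(\tau_v\xi^\rho)$. Replacing $\xi^\rho$ by $\xi$ here causes an error at most $C\|\psi_0(\xi)-\psi_0(\xi^\rho)\|_2$, which tends to $0$ as $\rho\to1$.

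So in the left-hand side of (2.1) we may replace $X_v$ by $\Xi^\gamma(v/N,\tau_v\xi)$, with an asymptotic $L^1$ error that vanishes with $\gamma$. The new summands have finite range of dependence. Their normalized sum converges in $L^1$ to $\int_R\phi\,\mathbb E[\psi\,\Xi^\gamma]\,dx$.

These numbers therefore converge as $\gamma\to0$. The functions $\psi$ under consideration are dense in $L^2$, since $u'>0$, and the $\Xi^\gamma$ are uniformly bounded. Hence $\Xi^\gamma$ converges weakly in $L^2(dx\otimes\mathbb P)$ to a function $\Xi_{\mathbf r}$, and (2.1) follows for all $\psi\in L^2$.

Taking $\phi,\psi\ge0$ gives $0\le\Xi_{\mathbf r}\le1$. The choices $\psi=1$ and $\psi=w_0$ give the last assertions. ∎

*Proof of Theorem 2.1(b).* We have $\partial G_N/\partial\xi_v=u'(\xi_v)X_v$. For $\mathbf r,\mathbf r'$, with optimal families $X,X'$, consider the overlap
$$O_N(\rho)=\frac1{N^2}\sum_vu'(\xi_v)X_v(\xi)\,u'(\xi_v^\rho)X'_v(\xi^\rho).$$
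Use (7.1) to replace $X$ by $\Xi_{\mathbf r}^\gamma$. Then use it with $\xi$ and $\xi^\rho$ exchanged to replace $X'$ by $\Xi_{\mathbf r'}^{\gamma'}$. The resulting sum has finite range of dependence and converges to $\mathcal B_\rho(\Xi^\gamma_{\mathbf r},\Xi^{\gamma'}_{\mathbf r'})$, where
$$\mathcal B_\rho(A,A')=\int\mathbb E\big[u'(\xi_0)u'(\xi_0^\rho)A(x,\xi)A'(x,\xi^\rho)\big]\,dx.$$
On bounded functions this form is weakly continuous in each argument. Letting $\gamma'\to0$ and then $\gamma\to0$ gives
$$O_N(\rho)\to\mathcal B_\rho(\Xi_{\mathbf r},\Xi_{\mathbf r'})\quad\text{in }L^1.\tag{7.2}$$
Moreover, $\mathbb E|O_N(\rho)|$ is bounded uniformly in $N$ and $\rho$.

For functions $A,A'$ in the Gaussian Sobolev space $W^{1,2}$, expansion in Hermite polynomials gives
$$\operatorname{Cov}(A,A')=\int_0^1\mathbb E\langle\nabla A(\xi),\nabla A'(\xi^\rho)\rangle\,d\rho.\tag{7.3}$$
By (7.2) and dominated convergence, the covariances tend to (2.2).

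Let $S_N=N^{-1}\sum_j\alpha_j(G_N(\mathbf r_j)-\mathbb EG_N(\mathbf r_j))$ and $\sigma^2=\sum\alpha_i\alpha_j\mathcal C(\mathbf r_i,\mathbf r_j)$. Apply (7.3) to $e^{itS_N}$ and $S_N$, and use (7.2). Locally uniformly in $t$,
$$\frac d{dt}\,\mathbb Ee^{itS_N}=-t\sigma^2\,\mathbb Ee^{itS_N}+o(1).$$
Hence $\mathbb Ee^{itS_N}\to e^{-\sigma^2t^2/2}$.

Finally, the Hermite expansion shows that
$$\mathcal B_\rho(\Xi_{\mathbf r},\Xi_{\mathbf r})\ge\int_R\big(\mathbb E[u'(\xi_0)\Xi_{\mathbf r}]\big)^2dx.$$
This is positive, because a family covers a positive proportion of the sites, so $\Xi_{\mathbf r}\not\equiv0$. ∎

*Proof of Corollary 2.2.* Summation by parts gives
$$\sum_kf(k/N)\lambda_k=-\int f'(\kappa)\,G_N(R,\kappa)\,d\kappa.$$
Repeat the preceding argument with this integral in place of a finite linear combination. Dominated convergence in $\kappa,\kappa',\rho$ applies. ∎

## References

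- [AW] M. Aizenman, J. Wehr, *Rounding effects of quenched randomness on first-order phase transitions*, Comm. Math. Phys. 130 (1990).
- [B] A. Borodin, *Riemann–Hilbert problem and the discrete Bessel kernel*, Int. Math. Res. Not. (2000).
- [BGHH] R. Basu, S. Ganguly, A. Hammond, M. Hegde, *Interlacing and scaling exponents for the geodesic watermelon in last passage percolation*, Comm. Math. Phys. 393 (2022).
- [BK] R. Burton, M. Keane, *Density and uniqueness in percolation*, Comm. Math. Phys. 121 (1989).
- [BM] T. Bodineau, J. Martin, *A universality property for last-passage percolation paths close to the axis*, Electron. Commun. Probab. 10 (2005).
- [BO] A. Borodin, G. Olshanski, *Stochastic dynamics related to Plancherel measure on partitions*, Amer. Math. Soc. Transl. 217 (2006).
- [BOO] A. Borodin, A. Okounkov, G. Olshanski, *Asymptotics of Plancherel measures for symmetric groups*, J. Amer. Math. Soc. 13 (2000).
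- [BS] J. Baik, T. Suidan, *A GUE central limit theorem and universality of directed first and last passage site percolation*, Int. Math. Res. Not. (2005).
- [C1] S. Chatterjee, *Fluctuations of eigenvalues and second order Poincaré inequalities*, Probab. Theory Related Fields 143 (2009).
- [C2] S. Chatterjee, *Central limit theorem for the free energy of the random field Ising model*, arXiv:1710.09013.
- [CKP] H. Cohn, R. Kenyon, J. Propp, *A variational principle for domino tilings*, J. Amer. Math. Soc. 14 (2001).
- [DHP] P. Dario, M. Harel, R. Peled, *Quantitative disorder effects in low-dimensional spin systems*, Comm. Math. Phys. 405 (2024).
- [G] C. Greene, *An extension of Schensted's theorem*, Adv. Math. 14 (1974).
- [IO] V. Ivanov, G. Olshanski, *Kerov's central limit theorem for the Plancherel measure on Young diagrams*, in Symmetric Functions 2001, Kluwer, 2002.
- [J1] K. Johansson, *Shape fluctuations and random matrices*, Comm. Math. Phys. 209 (2000).
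- [J2] K. Johansson, *Discrete orthogonal polynomial ensembles and the Plancherel measure*, Ann. of Math. 153 (2001).
- [JRS] C. Janjigian, F. Rassoul-Agha, T. Seppäläinen, *Differentiability of the shape function in the planar corner growth model*, arXiv:2611.33433.
- [KR] K. Krishnan, G. Ray, *Uniqueness and CLT for the ground state of the disordered monomer-dimer model on $\mathbb Z^d$*, arXiv:2406.13089.
- [LN] C. Licea, C. Newman, *Geodesics in two-dimensional first-passage percolation*, Ann. Probab. 24 (1996).
- [LS] B. Logan, L. Shepp, *A variational problem for random Young tableaux*, Adv. Math. 26 (1977).
- [NS] C. Newman, D. Stein, *Are there incongruent ground states in 2D Edwards–Anderson spin glasses?*, Comm. Math. Phys. 224 (2001).
- [NY] M. Noumi, Y. Yamada, *Tropical Robinson–Schensted–Knuth correspondence and birational Weyl group actions*, Adv. Stud. Pure Math. 40 (2004).
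- [S] S. Sheffield, *Random surfaces*, Astérisque 304 (2005).
- [VK] A. Vershik, S. Kerov, *Asymptotics of the Plancherel measure of the symmetric group and the limiting form of Young tableaux*, Soviet Math. Dokl. 18 (1977).
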